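\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\row}{\mathsf r}
\newcommand{\col}{\mathsf c}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\sz}[1]{\langle #1\rangle}
\newcommand{\bms}{m^{\operatorname{BMS}}}

\begin{document}
\title{The Jakobson--Naud spectral gap for\\ convex cocompact hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

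\begin{abstract}
Let $M$ be a non-elementary convex cocompact hyperbolic surface of infinite area whose limit set has dimension $\delta$. We prove that for every $\eps>0$ the Laplacian on $M$ has only finitely many resonances with $\Re s\ge\delta/2+\eps$. This is the resonance-free region conjectured by Jakobson and Naud. The bound on the imaginary parts is uniform over all finite covers of $M$. As an application, we expand the correlations of the geodesic flow up to an error $O(e^{-(\delta/2-\eps)t})$. The results follow from a fractal uncertainty principle with the optimal exponent. We prove it by combining an average over dilations with a Dolgopyat-type estimate for random words.
\end{abstract}

\section{Introduction}
\subsection{Resonance-free region}
Let $\Gamma<\operatorname{PSL}_2(\R)$ be a non-elementary, torsion-free, convex cocompact group such that $M=\Gamma\backslash\mathbb H^2$ has infinite area. Write $\Lambda$ for its limit set and $\delta\in(0,1)$ for its critical exponent, which equals the Hausdorff dimension of $\Lambda$. The resolvent $R_M(s)=(\Delta_M-s(1-s))^{-1}$ continues meromorphically to $\mathbb C$. Its poles are the resonances, and the rightmost one is $s=\delta$. Jakobson and Naud \cite{JN} introduced the quantity
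\[G(M)=\inf\{\sigma:\ M\text{ has finitely many resonances with }\Re s\ge\sigma\}\]
and conjectured that $G(M)=\delta/2$. We prove the conjectured upper bound for every such $M$.

\begin{thm}\label{main}
For every $\eps>0$ there is $b_0>0$ such that neither $M$ nor any finite cover of $M$ has a resonance in the region
\[\{\Re s\ge\delta/2+\eps,\ |\Im s|\ge b_0\}.\]
In particular $G(M)\le\delta/2$. In the part of this region where $\Re s\le1/2$, every $\chi\in C_c^\infty(M)$ satisfies $\|\chi R_M(s)\chi\|_{L^2\to L^2}\le C_{\chi,\eps}|\Im s|^{-2\Re s+\eps}$.
\end{thm}

The work of Patterson \cite{Pat} and Lax--Phillips \cite{LaP} gives $G(M)\le\min(\delta,1/2)$. Using Dolgopyat's method \cite{Dol}, Naud \cite{Nau} proved $G(M)<\delta$. Such a resonance-free strip, of unspecified width, was obtained in higher dimensions by Stoyanov \cite{Sto} and for geometrically finite manifolds with cusps by Li--Pan \cite{LP}. Dyatlov--Zahl \cite{DZ} reduced upper bounds for $G(M)$ to a fractal uncertainty principle. Along this route, Bourgain--Dyatlov proved $G(M)\le\delta-\eps(\delta)$ \cite{BD1} and $G(M)<1/2$ \cite{BD2}; see Soares \cite{Soa} for a recent refinement. For $\delta=1/2$, Cohen--Dyatlov \cite{CD} recently obtained the explicit gap $1/2-G(M)\ge1/40$. Theorem \ref{main} gives $1/4$ in that case.

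We do not prove the opposite inequality $G(M)\ge\delta/2$, which is the other half of the conjecture. Our argument uses the Ahlfors regularity of $\Lambda$ and does not cover cusps.

Let $M_n$ be the cover of $M$ defined by a uniformly random homomorphism from $\Gamma$ to the symmetric group $S_n$. Improving on Magee--Naud \cite{MN}, Calder\'on--Magee--Naud \cite{CMN} proved that for each compact $K\subset\{\Re s>\delta/2\}$, the resonances of $M_n$ and $M$ in $K$ agree with probability tending to $1$. Taking $K=[\delta/2+\eps,\delta]+i[-b_0,b_0]$ removes the restriction to compact sets.

\begin{cor}
For every $\eps>0$, with probability tending to $1$ as $n\to\infty$, the surfaces $M_n$ and $M$ have the same resonances in the whole half-plane $\Re s\ge\delta/2+\eps$.
\end{cor}

\subsection{Exponential mixing of the geodesic flow}
Let $\mathcal G_t$ be the geodesic flow on $\mathrm T^1M$ and $\bms$ the Bowen--Margulis--Sullivan probability measure. The flow mixes exponentially at some unspecified rate \cite{Sto}. We show that the rate is $\delta/2-\eps$ once finitely many terms are taken out.

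\begin{thm}\label{mix}
Fix $0<\eps<\delta/2$, and let $s_1,\dots,s_k$ be the resonances other than $\delta$ with $\Re s_j\ge\delta/2+\eps$. For $\phi,\psi\in C_c^7(\mathrm T^1M)$ there are polynomials $P_j$ such that for $t\ge0$,
\[\int\phi\cdot\psi\circ\mathcal G_t\,d\bms=\bms(\phi)\bms(\psi)+\sum_{j}P_j(t)e^{(s_j-\delta)t}+O\big(\|\phi\|_{C^7}\|\psi\|_{C^7}e^{-(\delta/2-\eps)t}\big).\]
\end{thm}

\subsection{On the proof of the main theorem}
Conjugate $\Gamma$ so that $\Lambda\subset\R$, and let $\mu$ be the $\delta$-dimensional Hausdorff measure on $\R$. On $\Lambda$ it is a Patterson--Sullivan measure \cite{Sul}. Both theorems come from the following estimate.

\begin{thm}[Optimal fractal uncertainty principle]\label{fup}
Let $\chi\in C_c^\infty(\R^2)$ vanish near the diagonal. For every $\eps>0$ and $|b|\ge1$, the operator on $L^2(\Lambda,\mu)$ with kernel $\chi(x,y)|x-y|^{ib}$ has norm at most $C_{\chi,\eps}|b|^{-\delta/2+\eps}$.
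\end{thm}

At resolution $1/|b|$ this operator is a matrix with about $|b|^\delta$ rows and columns, and the theorem asserts square-root cancellation. In the normalization of \cite{DZ} the exponent is $(1-\delta)/2$, the largest possible value.

Locally the operator is the Fourier transform between two M\"obius images of $\Lambda$. As in the fast Fourier transform, it factors into transforms on shorter ranges of scales, which we call windows, separated by diagonal phase factors. Discarding the phases gives a submultiplicative bound, as in \cite{DJ,BD2}. This loses a constant at each scale, so we have to use the phases.

Suppose that the norm exceeds the square-root bound by a power with exponent $\eta>0$. We split the operator into a part whose norm has a smaller exponent and a part whose rows are small. We then show that the rows can always be made smaller by a fixed power (Proposition \ref{key}). After finitely many rounds the second part is too small to matter, which contradicts the definition of $\eta$. Each round has two steps.
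\begin{itemize}
\item If one of the two sets is dilated by a uniformly distributed factor, the phases between windows cause cancellation, and the rows shrink on average (Proposition \ref{average}).
\item The group itself supplies the dilation, as the derivative of the word read in the earlier windows. This word is distributed according to a row of the matrix, over which we have little control. However, $\eta>0$ forces the distribution to have positive entropy (Lemma \ref{level}). By the nonlinearity of M\"obius maps, that is enough to equidistribute the derivative (Proposition \ref{flat}).
\end{itemize}

Using self-similarity to turn a small gain into a sharp exponent is in the spirit of Hochman \cite{Hoc} and Shmerkin \cite{Shm}, and averaging over a scaling parameter appears in Nazarov--Peres--Shmerkin \cite{NPS}. Lemma \ref{dolg} adapts the argument of \cite{BD1} and, like it, rests on Bourgain's sum-product theorem; Li \cite{Li} proves related estimates for random walks. The passage from an uncertainty principle to transfer operators follows the idea of Dyatlov--Zworski \cite{DZw}.

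\medskip
\textbf{Organization of the paper.}
\begin{itemize}
\item Section \ref{s:pre} collects facts on Schottky groups and on integral kernels.
\item Section \ref{s:red} reduces Theorem \ref{fup} to an estimate for the Fourier transform.
\item Section \ref{s:fil} states the key Proposition \ref{key}, which is proved in Sections \ref{s:avg}--\ref{s:key}.
\item Sections \ref{s:res} and \ref{s:mix} prove Theorems \ref{main} and \ref{mix}.
\end{itemize}

\textbf{Notation.} We write $f\ll g$ if $f\le Cg$, and $f\approx g$ if $f\ll g\ll f$. The constant may depend on $\Gamma$, on fixed exponents and on the number of factors in a construction, but never on the frequency. We write $f\lessapprox g$ if $f\ll\lambda^\kappa g$ for every $\kappa>0$, where $\lambda$ is the largest frequency under discussion. A kernel $T(x,y)$ on $X\times Y$ is identified with the operator $L^2(Y,\mu)\to L^2(X,\mu)$, whose norm is $\|T\|$ or $\|T\|_{X\times Y}$.

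\section{Preliminaries on Schottky groups and kernels}\label{s:pre}
\subsection{Schottky coding}
The group $\Gamma$ is a Schottky group \cite[Chapter 15]{Bor}. So we may assume that there are a finite alphabet with an involution $a\mapsto\bar a\ne a$, disjoint compact intervals $I_a\subset\R$, and generators $\gamma_a=\gamma_{\bar a}^{-1}$ such that $\gamma_a$ maps $(\R\cup\{\infty\})\setminus\operatorname{int}I_{\bar a}$ onto $I_a$. The limit set lies in the interior of $\cI=\bigcup_aI_a$.

A \emph{word} is a string $w=a_1\cdots a_k$ with $a_{i+1}\ne\bar a_i$. We concatenate words only when the result is a word. Put $\sz\emptyset=1$, and for nonempty $w$ put
\[\gamma_w=\gamma_{a_1}\cdots\gamma_{a_k},\quad\bar w=\bar a_k\cdots\bar a_1,\quad I_w=\gamma_{a_1\cdots a_{k-1}}I_{a_k},\quad\sz w=|I_w|,\quad z_w=\gamma_w\infty\in I_w.\]
The \emph{type} of $p\in\cI$ is the letter $a$ with $p\in I_a$. The word $w$ is \emph{admissible} for $p$ if it does not begin with this letter. In that case we set $p_w=\gamma_w^{-1}p$ and $t_w(p)=(\gamma_w^{-1})'(p)$. For nonempty $w$,
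\begin{equation}\label{tw}
p_w\in I_{\bar w},\qquad t_w(p)=c_w|p-z_w|^{-2},\qquad c_w=c_{\bar w}>0.
\end{equation}
We use the following standard estimates \cite[Section 2]{BD1}:
\begin{equation}\label{std}
\begin{gathered}
c_w\approx\sz w\approx\sz{\bar w},\qquad\sz{uw}\approx\sz u\sz w,\qquad\operatorname{dist}(I_{wa},I_{wa'})\gg\sz w\ \ (a\ne a'),\\
\mu(\Lambda\cap I_w)\approx\sz w^\delta,\qquad\mu(\Lambda\cap U)\ll|U|^\delta\ \text{ for every interval }U.
\end{gathered}
\end{equation}
Moreover $\sz w$ decays exponentially in the number of letters. In particular $t_w\approx\sz w$, the functions $\log t_w$ are uniformly Lipschitz, and $\sum_w\sz w^\sigma<\infty$ for $\sigma>\delta$.

Let $W_n$ be the set of nonempty words $w$ with $\sz w\le e^{-n}$ that have no shorter nonempty prefix with this property. For $w\in W_n$ the intervals $I_w$ are disjoint, cover $\Lambda$, and have length $\approx e^{-n}$. Let $W_n(p)$ consist of the words of $W_n$ admissible for $p$.

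\subsection{Pieces}
For $p\in I_a$ let $\Lambda_p=\Lambda\setminus I_a$ and $E_p=\{(x-p)^{-1}:x\in\Lambda_p\}$. A \emph{piece} is a set $X=tE_p+c$, together with the data $t>0$, $p\in\cI$, $c\in\R$. Its \emph{size} is $|X|=t$, and its \emph{state} is $(\log t,p)$. We have $\operatorname{diam}X\approx|X|$ and $\mu(X)\approx|X|^\delta$. We identify $X$ with $\Lambda_p$ by $x\mapsto t(x-p)^{-1}+c$.

If $w$ is admissible for $p$, then $\gamma_w\Lambda_{p_w}=\Lambda\cap I_w$, and
\[\frac1{\gamma_wx-p}=\frac{t_w(p)}{x-p_w}+\text{a constant independent of }x.\]
So the part $X_w$ of $X$ that corresponds to $\Lambda\cap I_w$ is again a piece. If $X$ has state $\theta=(\log t,p)$, then $X_w$ has state
\begin{equation}\label{state}
\theta w=(\log t+\log t_w(p),\ p_w).
\end{equation}
For states of the same type, $|\theta w-\theta'w|\le C_1|\theta-\theta'|$ with $C_1\ge1$ independent of $w$. To \emph{subdivide $X$ by $W_n$} means to partition it into the cells $X_w$, $w\in W_n(p)$. By \eqref{std}, an interval of length $r$ meets $O(1)$ disjoint cells of size $\approx r$.

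\subsection{Three facts about kernels}
Let $X,Y\subset\R$ be compact sets of finite $\mu$-measure, and let kernels be bounded.

\begin{lem}\label{schur}
Let $\alpha:X\to\R^2$ and $\beta:Y\to\R^2$ be measurable, and let $F\in C^5(\R^4)$ be supported in a fixed ball. Then $\|F(\alpha(x),\beta(y))T(x,y)\|\ll\|F\|_{C^5}\|T\|$.
\end{lem}
\begin{proof}
Apply Fourier inversion to $F$. We have $\|\hat F\|_{L^1}\ll\|F\|_{C^5}$, and multiplying $T$ by $e^{i\xi\cdot\alpha(x)}e^{i\xi'\cdot\beta(y)}$ preserves its norm.
\end{proof}

We call a real function $E(x,y)$ \emph{negligible} if it is a sum of $O(1)$ terms $F(\alpha(x),\beta(y))$ with $\|F\|_{C^5}\ll1$. Then $\|e^{iE}T\|\approx\|T\|$ for every $T$. For example, $\alpha(x)\beta(y)$ is negligible if $\sup|\alpha|\sup|\beta|\ll1$.

Let $\cP,\cQ$ be finite partitions of $X,Y$ into sets of positive measure. Throughout, $P$ denotes the cell of $x$ and $Q$ the cell of $y$, and $x_P\in P$, $y_Q\in Q$ are fixed points.

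\begin{lem}[Factorization]\label{factor}
Let $|e(P,Q)|=1$. The kernel $T_2(x,Q)\,e(P,Q)\,T_1(P,y)$ factors through $\ell^2(\cP\times\cQ)$ as $\bB\bD\bA$, where $\bD$ is multiplication by $e(P,Q)(\mu(P)\mu(Q))^{-1/2}$ and
\[\bA f(P,Q)=\mu(P)^{1/2}\int_QT_1(P,y)f(y)\,d\mu(y),\qquad\bB g(x)=\sum_Q\mu(Q)^{1/2}T_2(x,Q)g(P,Q).\]
Here $\bA=\bigoplus_Q\bA_Q$ and $\bB=\bigoplus_P\bB_P$, with $\|\bA_Q\|=\|T_1\|_{X\times Q}$ and $\|\bB_P\|=\|T_2\|_{P\times Y}$.
\end{lem}
This is immediate from the formulas.

\begin{lem}[Truncation]\label{trunc}
Let $T$ be a continuous kernel of finite rank on a product of two pieces. Let $T^{\sigma}$ be the part of its singular value decomposition with singular values greater than $\sigma$. Then $\|T-T^\sigma\|\le\sigma$, and for all $x,y$,
\begin{gather*}
\|T^\sigma(x,\cdot)\|\le\|T(x,\cdot)\|,\qquad\|T^\sigma(\cdot,y)\|\le\|T(\cdot,y)\|,\\
\|T^\sigma(\cdot,y)\|\le\sigma^{-1}\|T^*[T(\cdot,y)]\|,\qquad|T^\sigma(x,y)|\le\sigma^{-1}\|T(x,\cdot)\|\,\|T(\cdot,y)\|.
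\end{gather*}
\end{lem}
\begin{proof}
Write $T=\sum s_ie_i(x)\overline{f_i(y)}$ with continuous orthonormal $e_i$ and $f_i$. Then
\[\|T(x,\cdot)\|^2=\sum s_i^2|e_i(x)|^2,\quad\|T(\cdot,y)\|^2=\sum s_i^2|f_i(y)|^2,\quad\|T^*[T(\cdot,y)]\|^2=\sum s_i^4|f_i(y)|^2.\]
This gives the first three inequalities. The last follows by Cauchy--Schwarz.
\end{proof}

\section{Reduction to the Fourier transform}\label{s:red}
A pair of pieces $X=tE_p+c$, $Y=t'E_q+c'$ has \emph{frequency} $\lambda=tt'$ and \emph{parameter} $(\lambda,p,q)$. For a continuous function $\Phi$ on $X\times Y$, put
\[\cN(\Phi)=\cN_{X,Y}(\Phi)=\|e^{ixy}\Phi(x,y)\|_{X\times Y}.\]
If $\Phi$ is viewed as a function on $\Lambda_p\times\Lambda_q$, this number depends only on $\Phi$ and the parameter.

\begin{thm}\label{linear}
For every $\eps>0$, all pairs of frequency $\lambda\ge1$ satisfy $\cN(1)\ll\lambda^\eps$.
\end{thm}

\begin{proof}[\textbf{From Theorem \ref{linear} to Theorem \ref{fup}}]
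We may assume $b>0$. The set $\operatorname{supp}\chi\cap\Lambda^2$ is covered by finitely many disjoint rectangles $I_{va}\times I_{va'}$ with $a\ne a'$. By Lemma \ref{schur} and the identity $|\gamma x-\gamma y|^2=\gamma'(x)\gamma'(y)|x-y|^2$, it suffices to bound the kernel $|x-y|^{ib}$ on $(\Lambda\cap I_a)\times(\Lambda\cap I_{a'})$.

Partition both sets into the cells $\Lambda\cap I_w$, $w\in W_n$, where $e^{2n}=b$. Then
\[b\log|x-y|=b\log|x_P-y_Q|+\frac{b(x_P-x)}{y_Q-x_P}+\frac{b(y_Q-y)}{x_P-y_Q}+E.\]
The remainder $E$ is a function of $(x_P,\sqrt b(x-x_P))$ and $(y_Q,\sqrt b(y-y_Q))$ with bounded derivatives, so it is negligible. Apply Lemma \ref{factor} to the other three terms. We have $\|\bD\|\ll b^{\delta/2}$.

The block $\bB_P$ has the norm of the kernel $\exp(ib(x_P-x)/(y_Q-x_P))$ on $P\times(\Lambda\cap I_{a'})$. Replacing $y_Q$ by $y$ changes the phase by a negligible term. Since $\gamma_wx=z_w-c_w/(x-z_{\bar w})$, the set $x_P-P$ is a piece of size $\approx b^{-1/2}$. The map $y\mapsto b/(y-x_P)$ takes values in the piece $bE_{x_P}$ and multiplies $\mu$ by a factor $\approx b^\delta$. So Theorem \ref{linear} gives $\|\bB\|\ll b^{-\delta/2+\eps/2}$. By symmetry the same bound holds for $\bA$, and $\|\bB\bD\bA\|\ll b^{-\delta/2+\eps}$.
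\end{proof}

\section{Filters}\label{s:fil}
\subsection{The key proposition}
For a continuous function $\Phi$ on $X\times Y$, define
\[\row(\Phi,y)=\frac1{\mu(X)}\int_X|\Phi(x,y)|^2d\mu(x),\quad\row(\Phi)=\sup_y\row(\Phi,y),\quad\col(\Phi)=\sup_x\frac1{\mu(Y)}\int_Y|\Phi(x,y)|^2d\mu(y).\]
The Hilbert--Schmidt bound gives
\begin{equation}\label{HS}
\cN(\Phi)^2\ll\lambda^\delta\min(\row(\Phi),\col(\Phi)).
\end{equation}
Let
\[\eta=\limsup_{\lambda\to\infty}\ \sup_{p,q}\frac{\log\cN(1)}{\log\lambda}\le\frac\delta2.\]
Theorem \ref{linear} says that $\eta\le0$. \textbf{Until the end of Section \ref{s:key} we assume that $\eta>0$.} By definition, $\cN(1)\lessapprox\lambda^\eta$.

\begin{defn}
Let $\tau\ge0$. Property $\mathrm F(\tau)$ holds if, for some $\eps\in(0,\eta)$, every pair of frequency $\lambda\ge1$ carries a continuous function $\Phi$ with
\begin{equation}\label{filter}
\cN(1-\Phi)\lessapprox\lambda^{\eta-\eps},\qquad\row(\Phi)\lessapprox\lambda^{-\tau},\qquad\col(\Phi)\lessapprox1,
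\end{equation}
uniformly over all pairs. We call such a function a \emph{$\tau$-filter}.
\end{defn}
The first condition implies $\cN(\Phi)\lessapprox\lambda^\eta$. Each construction below may decrease $\eps$, in a way that does not depend on the pair.

\begin{prop}\label{key}
There is $c_*>0$, depending only on $\eta$, such that $\mathrm F(\tau)$ implies $\mathrm F(\tau+c_*)$ for every $\tau\ge0$.
\end{prop}

\begin{proof}[\textbf{From Proposition \ref{key} to Theorem \ref{linear}}]
The function $\Phi=1$ shows that $\mathrm F(0)$ holds. After finitely many steps we obtain $\mathrm F(\tau)$ with $\tau\ge\delta$. By \eqref{HS},
\[\cN(1)\le\cN(1-\Phi)+\cN(\Phi)\lessapprox\lambda^{\eta-\eps}+1.\]
This contradicts the definition of $\eta$.
\end{proof}

\subsection{Operations on filters}
\begin{lem}[Stability]\label{stable}
Let $(\lambda,p,q)$ and $(\lambda',p',q)$ be parameters with $\lambda,\lambda'\ge1$, with $p,p'$ of the same type, and with $|\lambda-\lambda'|+\lambda|p-p'|\ll1$. For any function $\Phi$ on $\Lambda_p\times\Lambda_q$, the values of $\cN(\Phi)$, $\row(\Phi,y)$ and $\col(\Phi)$ at the two parameters are comparable.
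\end{lem}
\begin{proof}
In the coordinates $\Lambda_p\times\Lambda_q$, the measures are comparable to constant multiples of $\mu$. Up to functions of one variable, the phase is $\lambda(x-p)^{-1}(y-q)^{-1}$. The difference of the two phases is negligible.
\end{proof}

We say that $\Phi$ has \emph{level $n$} if it is constant on each rectangle $X_u\times Y_v$ with $u,v\in W_n$. Let $\Phi^\flat$ be the function of level $n$ obtained by averaging $\Phi$ over these rectangles.

\begin{lem}\label{level}
Consider a pair of frequency $\lambda\approx e^n$.
\begin{enumerate}
\item We have $\cN(\Phi^\flat)\ll\cN(\Phi)$ and $\col(\Phi^\flat)\le\col(\Phi)$. Also $\row(\Phi^\flat,y)$ is at most the mean of $\row(\Phi,\cdot)$ over the cell of $y$.
\item If $\mathrm F(\tau)$ holds, there is a $\tau$-filter of level $n$ with $\sup|\Phi|^2\lessapprox\lambda^{\delta-\tau-\eta}$.
\end{enumerate}
\end{lem}
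\begin{proof}
Translate so that $0\in X\cap Y$. Then $xy-x_Py_Q=(x-x_P)y+x_P(y-y_Q)$ is negligible, so $\cN(\Phi)\approx\|e^{ix_Py_Q}\Phi\|$ for every $\Phi$. Averaging over rectangles composes the latter operator with an orthogonal projection on each side. Together with Jensen's inequality this proves (1).

For (2), take a $\tau$-filter $\Phi_0$. By (1) we may assume that it has level $n$. Let $T=e^{ix_Py_Q}\Phi_0$ and $\sigma=\lambda^{\eta/2}$, and define $\Phi$ by $T^\sigma=e^{ix_Py_Q}\Phi$. It has level $n$. By Lemma \ref{trunc} it satisfies \eqref{filter} with $\eps$ replaced by $\min(\eps,\eta/2)$, and
\[|\Phi|^2\le\lambda^{-\eta}\mu(X)\mu(Y)\,\row(\Phi_0)\col(\Phi_0)\lessapprox\lambda^{\delta-\tau-\eta}.\qedhere\]
\end{proof}

Let $\lambda\approx e^{n_1+\dots+n_k}$. Starting from $\cP_0=\{X\}$, obtain $\cP_j$ by subdividing each cell of $\cP_{j-1}$ by $W_{n_j}$. Starting from $\cQ_k=\{Y\}$, obtain $\cQ_{j-1}$ by subdividing each cell of $\cQ_j$ by $W_{n_j}$. Then
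\begin{equation}\label{dual}
|P||Q|\approx1\qquad(P\in\cP_j,\ Q\in\cQ_j).
\end{equation}
The \emph{$j$-th windows} are the pairs $(P,Q)$ with $P\in\cP_{j-1}$ and $Q\in\cQ_j$. They partition $X\times Y$ and have frequency $\approx e^{n_j}$.

\begin{lem}[Products]\label{product}
Suppose that $\Phi_j$ has level $n_j$ on every $j$-th window, and let $\Phi=\Phi_1\cdots\Phi_k$. Then
\[\cN(\Phi)\ll\prod_j\max\cN(\Phi_j),\qquad\row(\Phi)\le\prod_j\max\row(\Phi_j),\qquad\col(\Phi)\le\prod_j\max\col(\Phi_j),\]
where each maximum is over the $j$-th windows. If $\cN(1-\Phi_j)\lessapprox e^{(\eta-\eps)n_j}$ on all windows, then $\cN(1-\Phi)\lessapprox\lambda^\eta e^{-\eps\min_jn_j}$.
\end{lem}
\begin{proof}
Fix $1\le j<k$ and use the partitions $\cP_j,\cQ_j$. The function $\Theta_1=\Phi_1\cdots\Phi_j$ depends on $x$ only through $P$. The function $\Theta_2=\Phi_{j+1}\cdots\Phi_k$ depends on $y$ only through $Q$. By \eqref{dual}, the last term of
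\[xy=(x-x_P)y_Q+x_Py_Q+x_P(y-y_Q)+(x-x_P)(y-y_Q)\]
is negligible. Apply Lemma \ref{factor} with
\begin{equation}\label{T12}
T_1=e^{ix_P(y-y_Q)}\Theta_1,\qquad T_2=e^{i(x-x_P)y_Q}\Theta_2.
\end{equation}
We have $\|\bD\|\ll1$. Replacing $x_P$ by $x$ in $T_1$, or $y_Q$ by $y$ in $T_2$, is again a negligible change. Hence
\begin{equation}\label{AB}
\|\bA_Q\|\approx\cN_{X,Q}(\Theta_1),\qquad\|\bB_P\|\approx\cN_{P,Y}(\Theta_2).
\end{equation}
The bound on $\cN(\Phi)$ follows by induction on $k$. For $\row$, integrate $|\Theta_2|^2$ over each $P$ and then sum over $P$. The bound for $\col$ is symmetric. The last assertion follows from $1-\Phi=\sum_j\Phi_1\cdots\Phi_{j-1}(1-\Phi_j)$.
\end{proof}

\section{Averaging over dilations}\label{s:avg}
Put $c_0=(\sup_p\operatorname{diam}E_p)^{-2}$. Given $A\ge1$ and a large $m$, let $\mathbb L=c_0\Z\cap[e^m/A,Ae^m]$. This set has $O(e^m)$ elements, so the next estimate gains $e^{-\eta m/4}$ on average over \eqref{filter}.

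\begin{prop}\label{average}
Assume $\mathrm F(\tau)$ and fix $A$. There is $\eps>0$ such that, for all large $m$ and all $p,q\in\cI$, the pairs $(E_p,\lambda E_q)$ with $\lambda\in\mathbb L$ carry functions $\Psi_\lambda$ of level $m$ satisfying
\[\cN(1-\Psi_\lambda)\lessapprox e^{(\eta-\eps)m},\qquad\col(\Psi_\lambda)\lessapprox1,\qquad\sup_{y\in\Lambda_q}\sum_{\lambda\in\mathbb L}\row(\Psi_\lambda,y)\lessapprox e^{(1-\tau-\eta/4)m}.\]
\end{prop}

\begin{proof}
By Lemma \ref{level}(1) we may ignore the condition on the level. Put $\Delta=e^{m/2}$. It suffices to treat the $\lambda\in\mathbb L$ with $|\lambda-\lambda_0|\le\Delta$, for a fixed $\lambda_0\in\mathbb L$, and to bound their contribution to the sum by $\Delta e^{-(\tau+\eta/4)m}$ in the sense of $\lessapprox$. We work on $X=E_p$ and $Y=\lambda_0E_q$, where the kernel for the parameter $\lambda$ becomes $e^{i(\lambda/\lambda_0)xy}$.

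\emph{Step 1: a factorization in which only $\bD$ depends on $\lambda$.} Use four windows with $n_j=m/4$. Let $\Phi_j$ be a $\tau$-filter of level $m/4$ on each $j$-th window. Put $\Theta_1=\Phi_1\Phi_2$ and $\Theta_2=\Phi_3\Phi_4$, and let $P\in\cP_2$, $Q\in\cQ_2$. We have
\[|x_P|\ll1,\quad|x-x_P|\ll e^{-m/2},\quad|y_Q|\ll e^m,\quad|y-y_Q|\ll e^{m/2},\quad|\lambda/\lambda_0-1|\ll e^{-m/2}.\]
So $(\lambda/\lambda_0)xy$ differs by a negligible term from the phase of
\[k_\lambda(x,y)=\exp i\Big((x-x_P)y_Q+\frac\lambda{\lambda_0}x_Py_Q+x_P(y-y_Q)\Big).\]
By Lemma \ref{factor}, $T_\lambda:=k_\lambda\Theta_1\Theta_2=\bB\bD_\lambda\bA$. Here $\bA,\bB$ come from \eqref{T12} and do not depend on $\lambda$, while $\bD_\lambda$ is multiplication by $d_{PQ}e^{i\lambda x_Py_Q/\lambda_0}$ with $d_{PQ}\approx1$. Lemma \ref{product} and \eqref{AB} give
\begin{equation}\label{full}
\|\bA\|^2+\|\bB\|^2\lessapprox e^{\eta m}.
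\end{equation}
Factoring the two terms of $1-\Theta_1\Theta_2=(1-\Theta_1)+\Theta_1(1-\Theta_2)$ in the same way gives $\|k_\lambda-T_\lambda\|\lessapprox e^{(\eta-\eps)m}$ for some $\eps>0$.

Let $P_1\in\cP_1$ and $Q_3\in\cQ_3$. By \eqref{dual} and the Hilbert--Schmidt bound, $\cN(1_{P_1}\Phi_1)\lessapprox1$ on every first window, because $\col(\Phi_1)\lessapprox1$. Likewise $\cN(1_{Q_3}\Phi_4)\lessapprox1$ on every fourth window, because $\row(\Phi_4)\lessapprox1$. Lemma \ref{product} and \eqref{AB} therefore give
\begin{equation}\label{part}
\|1_{P_1}\bA\|^2+\|\bB1_{Q_3}\|^2\lessapprox e^{\eta m/2}.
\end{equation}
Here $1_{P_1}$ and $1_{Q_3}$ restrict to the indices $P\subset P_1$ and $Q\subset Q_3$.

\emph{Step 2: cancellation.} Fix $y\in Y$ and let $Q_0\in\cQ_2$ be its cell. We claim that
\begin{equation}\label{claim}
\sum_\lambda\|T_\lambda^*[T_\lambda(\cdot,y)]\|^2\lessapprox\Delta\,e^{3\eta m/2}e^{-\tau m}.
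\end{equation}
Let $g(P,Q)=1_{Q=Q_0}\,d_{PQ}\,\mu(P)^{1/2}T_1(P,y)$ and $u=\bB^*\bB g$. Neither depends on $\lambda$, and $\|\bB g\|^2=\mu(X)\,\row(\Theta_1\Theta_2,y)\lessapprox e^{-\tau m}$. We have $T_\lambda(\cdot,y)=\bB(e^{i\lambda x_Py_{Q_0}/\lambda_0}g)$, and $\bB^*\bB$ commutes with multiplication by functions of $P$. Hence
\[\|T_\lambda^*[T_\lambda(\cdot,y)]\|^2=\sum_Q\|\bA_Q^*v_{Q,\lambda}\|^2,\qquad v_{Q,\lambda}(P)=e^{i\lambda x_P(y_{Q_0}-y_Q)/\lambda_0}\,d_{PQ}\,u(P,Q).\]

First consider the cells $Q$ with $|y_Q-y_{Q_0}|\le e^{3m/4}$. They lie in $O(1)$ cells of $\cQ_3$. By \eqref{part}, the sum of $\|u(\cdot,Q)\|^2$ over them is $\lessapprox e^{\eta m/2}e^{-\tau m}$. By \eqref{full}, their contribution satisfies \eqref{claim}.

Now let $|y_Q-y_{Q_0}|>e^{3m/4}$. Fix a Schwartz function $\varphi\ge1_{[-1,1]}$ with $\hat\varphi$ supported in $(-1,1)$. By Poisson summation,
\[\sum_{\lambda\in c_0\Z}\varphi\Big(\frac{\lambda-\lambda_0}\Delta\Big)e^{i\lambda z}=0\qquad\text{if }\ \Delta^{-1}\le|z|\le c_0^{-1}.\]
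This applies to $z=(x_P-x_{P'})(y_{Q_0}-y_Q)/\lambda_0$ whenever $|x_P-x_{P'}|\ge Ae^{-m/4}$. Write $v_{Q,\lambda}=\sum_{P_1\in\cP_1}1_{P_1}v_{Q,\lambda}$, and expand $\sum_{\lambda\in c_0\Z}\varphi((\lambda-\lambda_0)/\Delta)\|\bA_Q^*v_{Q,\lambda}\|^2$. The cross terms vanish unless the two cells of $\cP_1$ are within distance $Ae^{-m/4}$, and each cell has $O(1)$ such neighbours. By \eqref{part}, the sum is
\[\ll\Delta\sum_{P_1}\|\bA_Q^*1_{P_1}\|^2\,\|1_{P_1}u(\cdot,Q)\|^2\lessapprox\Delta e^{\eta m/2}\|u(\cdot,Q)\|^2.\]
Since $\|u\|^2\lessapprox e^{\eta m}e^{-\tau m}$ by \eqref{full}, summing over $Q$ proves \eqref{claim}.

\emph{Step 3: truncation.} Let $\sigma=e^{7\eta m/8}$, and define $\Psi_\lambda$ by $T_\lambda^\sigma=k_\lambda\Psi_\lambda$. Lemma \ref{trunc} gives
\[\cN(1-\Psi_\lambda)\ll\|k_\lambda-T_\lambda\|+\sigma,\qquad\col(\Psi_\lambda)\le\col(\Theta_1\Theta_2)\lessapprox1.\]
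Together with \eqref{claim} it also gives
\[\sum_\lambda\row(\Psi_\lambda,y)\lessapprox\sigma^{-2}\Delta e^{3\eta m/2}e^{-\tau m}=\Delta e^{-(\tau+\eta/4)m}.\qedhere\]
\end{proof}

\section{Dolgopyat-type estimate and equidistribution}\label{s:dol}
For large $L$, let $\mathcal S_L$ be the set of states in $(e^{-L}\Z)^2$. For every state $\theta$ fix a rounding $[\theta]\in\mathcal S_L$ of the same type with $|[\theta]-\theta|\le2e^{-L}$. For each large $m$ fix a partition $\mathcal V_m$ of $\cI$ into intervals of length $\approx e^{-m}$. Given an initial state $\theta_0$ and a measure $\nu$ on words admissible for it, put
\[\mathcal M_m(\nu)=\sum_{V\in\mathcal V_m}\ \sup_U\ \nu\{w:\theta_0w\in U\times V\},\]
where $U$ runs over intervals of length $e^{-m}$. This quantity is monotone and subadditive in $\nu$. A bound close to $e^{-m}$ means that the size in the final state is equidistributed at scale $e^{-m}$, even when its second coordinate is known.

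\begin{prop}\label{flat}
Given $\eta,\kappa\in(0,1)$, there are positive integers $R,N$ with the following property. Let $m$ be large and $L=Rm/N$. For $1\le j\le N$ and $\theta=(\log t,p)\in\mathcal S_L$, let $\omega_j^\theta\ge0$ be weights on $W_L(p)$ with
\[\sum_w\omega_j^\theta(w)\le1,\qquad\max_w\omega_j^\theta(w)\le e^{-\eta L}.\]
For any state $\theta_0$, the measure $\nu(w_1\cdots w_N)=\prod_j\omega_j^{[\theta_0w_1\cdots w_{j-1}]}(w_j)$ satisfies
\[\mathcal M_m(\nu)\ll e^{-(1-\kappa)m}.\]
\end{prop}

The weights are arbitrary, except that they depend on the past only through the state rounded at scale $e^{-L}$. This scale will be much coarser than $e^{-m}$.

\subsection{Independent blocks}
We use Bourgain's theorem \cite{Bou} in the form given in \cite[Proposition 3.2]{BD1}.

\begin{thm}[Bourgain]\label{bourgain}
For every $\alpha_0>0$ there are $k_0\in\mathbb N$ and $\eps_0\in(0,1)$ such that the following holds. Let $C_0\ge1$ and $|\Xi|\ge1$, and let $\pi_1,\dots,\pi_{k_0}$ be measures of mass at most $1$ on $[C_0^{-1},C_0]$. Suppose that $\pi_i(U)\le C_0|U|^{\alpha_0}$ for all intervals $U$ with $|\Xi|^{-1}\le|U|\le|\Xi|^{-\eps_0}$. Then
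\[\Big|\int e^{i\Xi\zeta_1\cdots\zeta_{k_0}}\,d\pi_1\cdots d\pi_{k_0}\Big|\le C(C_0,\alpha_0)\,|\Xi|^{-\eps_0}.\]
\end{thm}

An \emph{$(\alpha,\beta)$-block of length $\ell$} is a measure $\nu$ of mass at most $1$ on words with the following two properties. The words in its support have $\sz w\approx e^{-\ell}$, a common first letter and a common last letter. For every interval $U$ with $e^{-\ell}\le|U|\le e^{-\beta\ell}$,
\begin{equation}\label{block}
\nu\{I_w\cap U\ne\emptyset\}+\nu\{I_{\bar w}\cap U\ne\emptyset\}\ll|U|^\alpha.
\end{equation}

\begin{lem}\label{dolg}
For every $\alpha>0$ there are $\beta,c>0$ and $K\in\mathbb N$ such that the following holds. Let $\nu_1,\dots,\nu_k$ be $(\alpha,\beta)$-blocks of length $\ell$. Let $f$ be a word and $p\in\cI$, with $w_1\cdots w_kf$ admissible for $p$ on the support. Then for $e^{K\ell}\le|\xi|<e^{k\ell}$,
\[\Big|\int t_{w_1\cdots w_kf}(p)^{i\xi}\,d\nu_1(w_1)\cdots d\nu_k(w_k)\Big|\ll e^{-c\ell}.\]
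\end{lem}

\begin{proof}
Take $k_0,\eps_0$ from Theorem \ref{bourgain} with $\alpha_0=\alpha/8$, and put $\beta=\eps_0/4$ and $K=5k_0+4$. Choose $j$ with $e^{(j+1)\ell}\le|\xi|<e^{(j+2)\ell}$. Then $5k_0+3\le j\le k-2$. Write the word as $uvu'$, where $u=w_1$ and $v=w_2\cdots w_{j+1}$. By \eqref{tw},
\[t_{uvu'}(p)=t_u(p)\,c_{vu'}\,|x-\gamma_vz|^{-2},\qquad x=p_u\in I_{\bar u},\quad z=z_{u'}\in I_{w_{j+2}}.\]
For fixed $v$, the first two factors depend only on $u$ and only on $u'$. Apply Cauchy--Schwarz in $u$ and in $u'$, and then H\"older's inequality in $v$. The fourth power of the modulus of our integral is at most
\begin{equation}\label{fourth}
\int(1+q)^{-2i\xi},\qquad1+q=\frac{(x-\gamma_vz)(x'-\gamma_vz')}{(x-\gamma_vz')(x'-\gamma_vz)}.
\end{equation}
The integration is over $v,x,z$ and independent copies $x',z'$ of $x,z$. Explicitly,
\[q=\frac{(x-x')(z-z')\sqrt{\gamma_v'(z)\gamma_v'(z')}}{(x-\gamma_vz')(x'-\gamma_vz)},\qquad|q|\ll e^{-j\ell}.\]
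By \eqref{block}, we may assume $|x-x'|,|z-z'|\ge e^{-\ell/4}$ at a cost $O(e^{-\alpha\ell/4})$. Fix such $x,x',z,z'$.

Write $v=f_0g_1f_1\cdots g_{k_0}f_{k_0}$, where each $g_i$ consists of two of the words $w_l$ and each $f_i$ of at least three. Fix the $f_i$. Since $\sz{f_i}\ll e^{-3\ell}$, the chain rule shows that $\gamma_v'(z)$ and $\gamma_v'(z')$ are constant multiples of $\zeta_1\cdots\zeta_{k_0}(1+O(e^{-3\ell}))$, where
\[\zeta_i=\zeta_i(g_i)=\frac{\gamma'_{f_{i-1}g_i}(z_{f_i})}{\sz{f_{i-1}}\,e^{-2\ell}}\approx1.\]
Also $\gamma_vz$ and $\gamma_vz'$ equal $z_{f_0}+O(e^{-3\ell})$. As $|\xi q|\ll e^{2\ell}$ and $|\xi|q^2\ll e^{-\ell}$, we get
\[-2\xi\log(1+q)=\Xi\,\zeta_1\cdots\zeta_{k_0}+O(e^{-\ell}),\qquad e^{\ell/2}\ll|\Xi|\ll e^{2\ell},\]
with $\Xi$ independent of the $g_i$.

It remains to check the hypothesis of Theorem \ref{bourgain}. Write $g_i=hh'$. By the chain rule and \eqref{tw}, $\zeta_i=a(h)b(h')|x_h-y_{h'}|^{-2}$, where
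\[x_h=\gamma_{f_{i-1}h}^{-1}\infty\in I_{\bar h},\qquad y_{h'}=\gamma_{h'}z_{f_i}\in I_{h'}.\]
Let $U$ be an interval with $e^{-2\ell}\ll|U|\ll e^{-2\beta\ell}$, and let $\pi$ be the measure of the set $\{\zeta_i\in U\}$. By Cauchy--Schwarz, the quadruples $(h_1,h_2,h_1',h_2')$ for which all four pairs $(h_l,h'_{l'})$ lie in this set have measure at least $\pi^4$. Dividing the product of the two diagonal values of $\zeta_i$ by the product of the other two cancels $a$ and $b$. So the cross-ratio of $x_{h_1},x_{h_2},y_{h_1'},y_{h_2'}$ is $1+O(|U|)$, which gives
\[|x_{h_1}-x_{h_2}|\,|y_{h_1'}-y_{h_2'}|\ll|U|.\]
One of the two factors is $\ll|U|^{1/2}$, and \eqref{block} gives $\pi^4\ll|U|^{\alpha/2}$. Theorem \ref{bourgain} now bounds \eqref{fourth} by $O(e^{-\alpha\ell/4}+e^{-\eps_0\ell/2})$.
\end{proof}

\begin{lem}\label{indep}
Let $\alpha,\beta,c,K$ be as in Lemma \ref{dolg}. Choose integers $k>2K/\kappa$ and $G\ge k/c$, and put $\ell=m/k$. If $\nu$ is the concatenation of $2Gk$ independent $(\alpha,\beta)$-blocks of length $\ell$, then $\mathcal M_m(\nu)\ll e^{-(1-\kappa/2)m}$.
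\end{lem}
\begin{proof}
Write the word as $w=u_1f_1\cdots u_Gf_G$, where each $u_i$ and $f_i$ consists of $k$ blocks. By subadditivity we may fix the $f_i$. Let $\theta_0=(\log t,p)$. Then $p_w$ lies in $I_{\bar f_G}$, which meets $O(1)$ intervals of $\mathcal V_m$. Moreover
\[\log t_w(p)=S+O(e^{-m}),\qquad S=\log t_{u_1f_1}(p)+\sum_{i=2}^G\log t_{u_if_i}(z_{\bar f_{i-1}}).\]
The summands of $S$ are independent. By Lemma \ref{dolg}, $|\int e^{i\xi S}|\ll e^{-cG\ell}\le e^{-m}$ for $e^{K\ell}\le|\xi|<e^m$. Using the majorant $\varphi$ from Section \ref{s:avg}, the measure of $\{|S-r|\le e^{-m}\}$ is, for any $r$,
\[\ll e^{-m}\int_{|\xi|<e^m}\Big|\int e^{i\xi S}\Big|\,d\xi\ll e^{-m}e^{K\ell}\le e^{-(1-\kappa/2)m}.\qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{flat}}
Put $\alpha=\eta/2$, and take $\beta,k,G$ and $\ell=m/k$ as above. Choose an integer $N_1\ge\max(8G/\kappa,5/\beta)$, and let $R=2G$ and $N=2GkN_1$. Then $\ell=N_1L$. Group $w_1,\dots,w_N$ into $2Gk$ consecutive runs of $N_1$ words.

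For any state $\theta$, let $\bar\omega_j^\theta$ be the sum of $\omega_j^{\theta'}$ over the $O(1)$ states $\theta'\in\mathcal S_L$ of the same type with $|\theta'-\theta|\le(2C_1+2)e^{-L}$. These weights have sum $\ll1$ and maximum $\ll e^{-\eta L}$. For the $i$-th run and $\theta\in\mathcal S_L$, define
\[\nu_i^\theta(v_1\cdots v_{N_1})=\prod_{j=1}^{N_1}\bar\omega_{(i-1)N_1+j}^{\theta v_1\cdots v_{j-1}}(v_j).\]
By the Lipschitz bound after \eqref{state}, $\nu(w)$ is at most the product over $i$ of $\nu_i^{\theta_i}$ evaluated on the $i$-th run, where $\theta_i$ is the rounded state at the start of that run. The size at that moment is determined up to a bounded factor, so $\theta_i$ takes $O(e^{2L})$ values. Fix all the $\theta_i$, and also the first and last letter of each run. This shows that $\nu$ is bounded by a sum of $O(e^{4GkL})=O(e^{\kappa m/2})$ product measures.

By Lemma \ref{indep}, it remains to show that $\nu_i^\theta$, whose mass is $O(1)$, satisfies \eqref{block}. Let $e^{-\ell}\le|U|\le e^{-\beta\ell}$. By \eqref{std}, the words with $I_w\cap U\ne\emptyset$ have a common prefix $v$ with $\sz v\ll|U|$. Likewise, those with $I_{\bar w}\cap U\ne\emptyset$ have such a common suffix.

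Let $j$ be the largest integer with $(j+1)L\le\log(1/|U|)$. For large $L$, the prefix (or suffix) $v$ contains the first (or last) $j$ of the words $v_1,\dots,v_{N_1}$. Each of these has $O(L)$ letters, so there are $O(L^{N_1})$ possibilities for them. Their weights are $\ll e^{-\eta L}$ each, and the weights of the other words sum to $O(1)$. So the measure in question is
\[\ll L^{N_1}e^{-\eta jL}\le L^{N_1}e^{2\eta L}|U|^\eta\ll|U|^{\eta/2}.\]
The last step uses $|U|\le e^{-\beta\ell}\le e^{-5L}$.\qed

\section{Proof of Proposition \ref{key}}\label{s:key}
Assume $\mathrm F(\tau)$. Take $R,N$ from Proposition \ref{flat} with $\kappa=\eta/8$. They depend only on $\eta$. Let $(X,Y)$ be a pair with parameter $(\lambda,p,q)$, where we may assume that $\lambda$ is large. Define $m$ and $L$ by
\[\lambda=e^{(R+1)m},\qquad NL=Rm.\]
We use $N+1$ windows, with $n_1=\dots=n_N=L$ and $n_{N+1}=m$.

\textbf{The first $N$ windows.} Let $1\le j\le N$ and $Q\in\cQ_j$, and let $\theta\in\mathcal S_L$ be the rounded state of some cell of $\cP_{j-1}$. By Lemma \ref{level}(2), the pair formed by a piece with state $\theta$ and by $Q$ carries a $\tau$-filter $\Phi_j^{\theta,Q}$ of level $L$ with
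\[\sup|\Phi_j^{\theta,Q}|^2\lessapprox e^{(\delta-\tau-\eta)L}.\]
On each $j$-th window $(P,Q)$, let $\Phi_j$ be $\Phi_j^{\theta,Q}$, where $\theta$ is the rounded state of $P$. By Lemma \ref{stable} it is a $\tau$-filter on this window.

\textbf{The last window.} For each $V\in\mathcal V_m$ choose $p_V\in V$. Let $\Psi^V_{\lambda'}$, $\lambda'\in\mathbb L$, be given by Proposition \ref{average} for $(p_V,q)$, with $A$ a sufficiently large constant. A last window $(P,Y)$, $P\in\cP_N$, has a parameter $(\lambda'',p'',q)$ with $\lambda''\approx e^m$. On it we let $\Psi=\Psi^V_{\lambda'}$, where $V\ni p''$ and $\lambda'$ is a point of $\mathbb L$ nearest to $\lambda''$. Lemma \ref{stable} applies here too.

Put $\Phi=\Phi_1\cdots\Phi_N\Psi$. Since $L$ and $m$ are fixed multiples of $\log\lambda$, Lemma \ref{product} gives $\col(\Phi)\lessapprox1$ and $\cN(1-\Phi)\lessapprox\lambda^{\eta-\eps}$ for some $\eps>0$.

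\textbf{The rows.} Fix $y\in Y$, and let $Q_j\in\cQ_j$ be its cells. For $w\in W_L$, let $\Phi_j^{\theta,Q_j}(w,y)$ be the value of the filter on the cell indexed by $w$. Define
\[\omega_j^\theta(w)=e^{(\tau-\delta)L}\,|\Phi_j^{\theta,Q_j}(w,y)|^2,\]
and $\omega_j^\theta=0$ for the states that do not occur. These weights have sum $\lessapprox1$ and maximum $\lessapprox e^{-\eta L}$. After division by a common factor $\lessapprox1$, they satisfy the hypotheses of Proposition \ref{flat}. Let $\nu$ be the corresponding measure, with $\theta_0$ the state of $X$. Then $\mathcal M_m(\nu)\lessapprox e^{-(1-\eta/8)m}$.

The cells of $\cP_N$ are the pieces $X_w$ with $w=w_1\cdots w_N$, and $\mu(X_w)\approx e^{-\delta NL}\mu(X)$. Therefore
\[\row(\Phi,y)\lessapprox e^{-\tau NL}\sum_w\nu(w)\,\row(\Psi|_{X_w\times Y},y).\]
The words $w$ assigned to a given $(V,\lambda')$ have $\theta_0w\in U\times V$, for an interval $U$ of length $O(e^{-m})$. By Lemma \ref{stable} and Proposition \ref{average},
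\begin{align*}
\row(\Phi,y)&\lessapprox e^{-\tau NL}\,\mathcal M_m(\nu)\,\max_V\sum_{\lambda'\in\mathbb L}\row(\Psi^V_{\lambda'},y)\\
&\lessapprox e^{-\tau NL}\,e^{-(1-\eta/8)m}\,e^{(1-\tau-\eta/4)m}=\lambda^{-\tau}e^{-\eta m/8}.
\end{align*}
So $\mathrm F(\tau+c_*)$ holds with $c_*=\eta/(8R+8)$. This proves Proposition \ref{key}, and with it Theorems \ref{linear} and \ref{fup}.\qed

\section{Resonance-free region}\label{s:res}
We first put Theorem \ref{fup} in discrete form. Let $h=1/|b|$ be small.

\begin{lem}\label{matrix}
Let $\chi$ be as in Theorem \ref{fup}, let $\eps>0$, and let $1\le A\le h^{-1/2}$. Let $(x_i)$ and $(y_j)$ be families of points within $Ah$ of $\Lambda$, each having at most $A$ members in any interval of length $h$. Then the matrix $(\chi(x_i,y_j)|x_i-y_j|^{ib})$ has norm $\ll A^{O(1)}h^{-\delta/2-\eps}$ on $\ell^2$.
\end{lem}
\begin{proof}
Assign each point to a nearest cell $\Lambda\cap I_w$, $w\in W_{\log|b|}$. After splitting each family into $O(A^2)$ parts, we may assume that distinct points have distinct cells. The cells have measure $\approx h^\delta$. So the norm is $\approx h^{-\delta}\|T\|$, where the kernel $T$ equals the $(i,j)$ entry on the product of the corresponding cells.

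Fix $\tilde\chi$ as in Theorem \ref{fup} with $\tilde\chi=1$ near $\operatorname{supp}\chi$. On the union of these rectangles, $T$ is $\tilde\chi(x,y)|x-y|^{ib}$ times a function of $(x,(x_i-x)/(Ah))$ and $(y,(y_j-y)/(Ah))$ whose $C^5$ norm is $O(A^5)$. Apply Lemma \ref{schur} and Theorem \ref{fup}.
\end{proof}

Let $\rho$ be a unitary representation of $\Gamma$ on a finite-dimensional space. On vector-valued functions on $\cI$, define
\[L_sf(p)=\sum_{a:\,p\notin I_a}t_a(p)^s\rho(\gamma_a)f(p_a).\]
Let $\rho$ be the permutation representation of a finite cover $M'$. The Selberg zeta function of $M'$ is the Fredholm determinant of $1-L_s$ on the Bergman space of the discs with diameters $I_a$. Its zeros in $\Re s>0$ are the resonances of $M'$; see \cite[Chapters 10 and 15]{Bor} and \cite{MN}. So $s$ with $\Re s>0$ is a resonance of $M'$ exactly when $L_sf=f$ has a nonzero solution in that space.

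\begin{prop}\label{transfer}
For every $\eps>0$ there is $b_0$ with the following property. For all $\rho$, all $s=\sigma+ib$ with $\delta/2+\eps\le\sigma\le1$ and $|b|\ge b_0$, and all $f\in H^1(\cI)$,
\[\|f\|_{H^1}\ll|b|^4\,\|(1-L_s)f\|_{H^1},\]
with a constant independent of $\rho$.
\end{prop}
\begin{proof}
Let $h=1/|b|$ and $W=W_{\log|b|}$. The intervals $I_{\bar w}$, $w\in W$, have length $\approx h$ and bounded overlap by \eqref{std}. Let $\Omega$ be their union, and put
\[\|f\|_*^2=\int_\Omega(|f|^2+h^2|f'|^2)\,dp,\qquad\mathcal Lf(p)=\sum_{w\in W(p)}t_w(p)^s\rho(\gamma_w)f(p_w).\]
Fix a letter $a$. On $I_a$, \eqref{tw} gives
\[\mathcal Lf=\sum_w|p-z_w|^{-2ib}F_w,\qquad F_w(p)=c_w^s|p-z_w|^{-2\sigma}\rho(\gamma_w)f(p_w).\]
Changing variables from $p$ to $p_w$, we find
\begin{equation}\label{Fw}
\sum_w\|F_w\|_{H^1(I_a)}^2\ll h^{2\sigma-1}\|f\|_*^2.
\end{equation}
Apply Lemma \ref{matrix} with frequency $-2b$ to the points $z_w$ and the points of $\Omega\cap I_a\cap(r+h\Z)$, and integrate over $r\in[0,h]$. For constant vectors $g_w$ this gives
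\[\int_{\Omega\cap I_a}\Big|\sum_w|p-z_w|^{-2ib}g_w\Big|^2dp\ll h^{1-\delta-\eps}\sum_w|g_w|^2.\]
Write $F_w(p)=F_w(p_0)+\int_{p_0}^pF_w'$, where $p_0$ is the left endpoint of $I_a$. By Minkowski's inequality, the same bound holds with the functions $F_w$ in place of $g_w$ and $\sum\|F_w\|_{H^1}^2$ on the right.

The function $h(\mathcal Lf)'$ is a sum of the same form, with $F_w$ multiplied by $-2ibh/(p-z_w)$, plus $h\sum|p-z_w|^{-2ib}F_w'$. Since $\#W\ll h^{-\delta}$, the last sum has squared $L^2$ norm $\ll h^{2-\delta}\sum\|F_w\|_{H^1}^2$. By \eqref{Fw},
\[\|\mathcal Lf\|_*^2\ll h^{2\sigma-\delta-\eps}\|f\|_*^2\le h^\eps\|f\|_*^2.\]
So $\|\mathcal Lf\|_*\le\frac12\|f\|_*$ for large $|b|$. The triangle inequality and \eqref{Fw} also give $\|\mathcal Lf\|_{H^1}\ll h^{-2}\|f\|_*$.

Let $g=(1-L_s)f$. Iterating $f=L_sf+g$ yields
\[f=\mathcal Lf+\sum_vt_v(p)^s\rho(\gamma_v)g(p_v),\]
where $v$ runs over the proper prefixes of words in $W(p)$, including the empty word. There are $O(h^{-1})$ terms, each of $H^1$ norm $\ll h^{-1}\|g\|_{H^1}$. Hence $\|f\|_*\ll h^{-2}\|g\|_{H^1}$, and then $\|f\|_{H^1}\ll h^{-4}\|g\|_{H^1}$.
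\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Every resonance of a finite cover has $\Re s\le\delta$. So Proposition \ref{transfer} proves the first assertion.

For the resolvent bound we use \cite[Theorem 3]{DZ}. Let $\mathcal B_\chi$ be the operator with kernel $h^{-1/2}\chi(x,y)|x-y|^{2i/h}$ with respect to Lebesgue measure, and let $\Lambda(r)$ be the $r$-neighbourhood of $\Lambda$. Suppose that for each $\eps>0$ there is $\varrho\in(0,1)$ such that
\[\|1_{\Lambda(Ch^\varrho)}\,\mathcal B_\chi\,1_{\Lambda(Ch^\varrho)}\|\ll h^{\beta-\eps}\]
for all $C$ and all $\chi$ supported off the diagonal. The cited theorem then gives our resolvent bound for $1/2-\beta+\eps\le\Re s\le1/2$ and large $|\Im s|$. It is stated on the circle, and the Cayley transform changes the kernel only by functions of one variable.

Decompose $L^2(\R)$ as the direct integral of the spaces $\ell^2(r+h\Z)$, and apply Lemma \ref{matrix} with $A\approx h^{\varrho-1}$. The norm above is $\ll h^{(1-\delta)/2-\eps/2-O(1-\varrho)}$. Taking $\varrho$ close to $1$ verifies the hypothesis with $\beta=(1-\delta)/2$.
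\end{proof}

\section{Exponential mixing}\label{s:mix}
In this section $\rho$ is trivial.

\begin{lem}\label{mero}
The operator $(1-L_s)^{-1}$ on $H^1(\cI)$ is meromorphic for $\Re s>0$, and its poles are resonances of $M$.
\end{lem}
\begin{proof}
Let $\sigma=\Re s>0$. The operator $f\mapsto(L_s^kf)'$ is the sum of a compact operator and $f\mapsto\sum t_w^{s+1}f'(p_w)$, where $w$ runs over admissible words with $k$ letters. By Cauchy--Schwarz, the latter has squared norm $\ll\sum\sz w^{2\sigma+1}$, which decays exponentially in $k$. So $L_s$ has essential spectral radius less than $1$. For $\sigma>\delta$ the series $\sum_kL_s^k$ converges, and the analytic Fredholm theorem gives the first assertion.

At a pole there is a nonzero $f=L_sf$ in $H^1$. Put $f_k(p)=\sum t_w(p)^sf(z_{\bar w})$, summed over the same words. By \eqref{tw}, $f_k$ extends holomorphically to the discs. Applying $f=L_sf$ at the points $z_{\bar w}$ gives
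\[f_{k+1}(p)-f_k(p)=\sum_{w,a}t_w(p)^s\big(t_a(p_w)^s-t_a(z_{\bar w})^s\big)f(z_{\overline{wa}})=O\Big(\sum_w\sz w^{\sigma+1}\Big)\]
on the discs. On $\cI$ we have $|f-f_k|\ll\sum\sz w^{\sigma+1/2}\|f'\|_{L^2(I_{\bar w})}$, which tends to $0$ by Cauchy--Schwarz. So $f$ has a bounded holomorphic extension, and $s$ is a resonance.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{mix}}]
Use Hopf coordinates $(x,y,r)$, in which $\gamma(x,y,r)=(\gamma x,\gamma y,r-\log\gamma'(x))$ and the flow translates $r$. Up to a constant, $\bms$ lifts to $|x-y|^{-2\delta}d\mu(x)d\mu(y)dr$ on $\Lambda^2\times\R$. Its support in $\mathrm T^1M$ is compact, and each point of the support has a lift with $x,y$ of different types. By a partition of unity, we may assume that $\phi,\psi$ are the $\Gamma$-periodizations of compactly supported functions $\tilde\phi$ on $I_a\times I_{a'}\times\R$ and $\tilde\psi$ on $I_c\times I_{c'}\times\R$, with $a\ne a'$ and $c\ne c'$.

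Put $\phi_1=|x-y|^{-2\delta}\tilde\phi$. Unfolding and substituting $x=\gamma_w^{-1}p$, the correlation becomes
\[\sum_w\int(\gamma_w^{-1})'(p)^\delta\,\phi_1(\gamma_w^{-1}p,y,r)\,\tilde\psi\big(p,\gamma_wy,r+t+\log(\gamma_w^{-1})'(p)\big)\,d\mu(p)d\mu(y)dr.\]
A nonzero term has $(\gamma_w^{-1})'(p)\approx e^{-t}$. Suppose such a term has $w$ beginning with $c$. Then $\gamma_wy\notin I_w$, so $w$ ends with $\overline{a'}$. Hence $\bar w$ is admissible for $x$, and $(\gamma_w^{-1})'(p)\gg1$. For large $t$, therefore, the correlation equals the sum $\mathcal C(t)$ over nonempty words admissible for $p$. In a nonzero term of $\mathcal C(t)$, the word $w$ ends with $\bar a$, so $\gamma_wy\in I_w$. The function $\mathcal C$ vanishes for very negative $t$.

Let $s=\delta+z$, and put $F=\int e^{zr}\phi_1\,dr$ and $H=\int e^{-zr}\tilde\psi\,dr$. For $\Re z>0$,
\[\int_\R e^{-zt}\mathcal C(t)\,dt=\iint\sum_wt_w(p)^sF(p_w,y)H(p,\gamma_wy)\,d\mu(p)d\mu(y).\]
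For a nonempty word $u$, let $u^-$ be $u$ without its last letter. Put $H_u(p)=H(p,z_u)$ and $H_\emptyset=0$. Telescoping over the prefixes of $w$, the inner sum becomes
\[\sum_ut_u(p)^s(H_u-H_{u^-})(p)\,\big[(1-L_s)^{-1}F(\cdot,y)\big](p_u)+\sum_wt_w(p)^sF(p_w,y)\big(H(p,\gamma_wy)-H_w(p)\big).\]
In the nonzero terms, the differences of $H$ are $O(\sz u\|\psi\|_{C^1})$ and $O(\sz w\|\psi\|_{C^1})$. So both series converge for $\Re s>0$ away from the poles in Lemma \ref{mero}.

Integration by parts in $r$ gives $\|F(\cdot,y)\|_{H^1}\ll(1+|z|)^{-6}\|\phi\|_{C^7}$ in vertical strips. By Proposition \ref{transfer}, the Laplace transform is $O(|z|^{-2}\|\phi\|_{C^7}\|\psi\|_{C^7})$ for $\delta/2+\eps/2\le\Re s\le1$ and large $|\Im s|$. Now shift the contour in the inversion formula to a line $\Re s=\sigma$ without poles, where $\delta/2+\eps/2<\sigma<\delta/2+\eps$. The line integral is bounded by the stated error term. Each pole $s_j$ contributes $P_j(t)e^{(s_j-\delta)t}$, and those with $\Re s_j<\delta/2+\eps$ are absorbed in the error. Since the flow is mixing \cite{Rud}, the terms with $\Re s_j=\delta$ add up to the constant $\bms(\phi)\bms(\psi)$.
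\end{proof}

\end{document}
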